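\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\od}{o_\delta(1)}
\newcommand{\one}{\mathbf{1}}

\title[Sharp propagation of chaos for Coulomb and Riesz diffusions]
{Sharp propagation of chaos for Coulomb and Riesz diffusions in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove sharp local propagation of chaos for $N$ Brownian particles on the torus with Coulomb or Riesz repulsion, without cutoff, at every temperature and on every bounded time interval. For the three-dimensional Coulomb gas, the relative entropy of $k$ particles is of order $k^2/N^2$. This rate fails when the potential is not square integrable, and we find the rate that replaces it for a range of potentials including Coulomb in dimensions four and five. The proof uses the BBGKY hierarchy, and controls the singular part of the force by the Fisher information of one more particle.
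\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge3$ and $0<s\le d-2$. We consider $N$ particles on the torus $\T$ solving
\begin{equation}\label{sde}
dX^{i}_t=-\frac1N\sum_{j\ne i}\nabla g(X^i_t-X^j_t)\,dt+\sqrt2\,dB^i_t ,
\end{equation}
where the $B^i$ are independent Brownian motions and $g$ is the periodic Riesz potential
$$g=c_0\int_0^\infty t^{\frac{d-s}2-1}(p_t-1)\,dt+c_1 .$$
Here $p_t$ is the heat kernel of $\T$, the coupling $c_0>0$ is arbitrary, and $c_1$ is chosen so that $g\ge1$. Near the origin, $g$ is a positive multiple of $|x|^{-s}$ plus a smooth function. The case $s=d-2$ is the Coulomb gas. Since $\Delta g$ is bounded above, $\sum_{i\ne j}g(X^i_t-X^j_t)-C_Nt$ is a local supermartingale. Particles starting from distinct points therefore never collide, and \eqref{sde} is well posed.

Let $\mu^{k,N}_t$ be the law of $(X^1_t,\dots,X^k_t)$, and let $\mu_t$ be a probability density solving the mean-field equation
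\begin{equation}\label{mf}
\partial_t\mu=\Delta\mu+\nabla\cdot(\mu\,\nabla g*\mu).
\end{equation}
Our aim is to find the size of the relative entropy $H^k_t:=H(\mu_t^{k,N}|\mu_t^{\otimes k})$.

Quantitative results for \eqref{sde} come from global functionals: the relative entropy of Jabin and Wang \cite{JW}, the modulated energy of Serfaty \cite{S}, and the modulated free energy of Bresch, Jabin and Wang \cite{BJW}; see also \cite{RS,CRS}, and \cite{LiLiu} for an approach by trajectories. With the sharp commutator estimates \cite{HRS}, the modulated energy has an error of order $N^{s/d-1}$. This corresponds to $H^k_t=O(kN^{s/d-1})$, that is, $O(kN^{-2/3})$ for the Coulomb gas in dimension three. Partition function estimates can improve such bounds, as Delgadino and Gvalani \cite{DG} showed for the log gas. However, even $H^N_t=O(1)$ only gives $H^k_t=O(k/N)$ by subadditivity.

Lacker \cite{L} discovered that the optimal rate for bounded or Lipschitz forces is $k^2/N^2$, by estimating $H^k_t$ along the BBGKY hierarchy. His method has been extended to uniform in time bounds \cite{LL}, to the $\chi^2$ divergence \cite{HR}, to some $L^p$ forces \cite{Han}, and by Wang \cite{W} to divergence free $W^{-1,\infty}$ forces at high temperature. Duerinckx and Jabin \cite{DJ} estimated correlations for square integrable forces. The Coulomb force in dimension $d\ge3$ belongs to none of these classes.

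We start from the idea used by Grass, Guillin and Poquet \cite{GGP}, after \cite{W}, to treat diffusion coefficients that depend on the empirical measure. The part of the hierarchy that entropy increments cannot control is charged to the Fisher information $I^{k+1}$ of the next level. This leads to
\begin{equation}\label{ggp}
\frac{d}{dt}H^k\le-a_1I^k+a_2I^{k+1}+Mk(H^{k+1}-H^k)+M\frac{k^2}{N^2},
\end{equation}
which can be solved when $a_2<a_1$. They also indicate a $\chi^2$ version, valid for a short time. We obtain a system of this kind for \eqref{sde}. To our knowledge, it gives the first optimal local rate for a Coulomb gas in dimension larger than two. The rate depends on
$$\kappa=\kappa_N:=\begin{cases}1&\text{if }s<d/2,\\ \log N&\text{if }s=d/2,\\ N^{2-d/s}&\text{if }s>d/2,\end{cases}$$
which is the order of $\int\min(g,N)^2$.

\begin{theorem}\label{main}
Let $T>0$, and assume the following.
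\begin{enumerate}
\item[(i)] \emph{Singularity:} $0<s\le d-2$ and $s<2d/3$.
\item[(ii)] \emph{Regular limit:} $\mu$ is a smooth positive solution of \eqref{mf} on $[0,T]\times\T$.
\item[(iii)] \emph{Initial law:} either \emph{(a)} $s\le d/3$ and $\mu_0^{N,N}=\mu_0^{\otimes N}$, or \emph{(b)} $\mu_0^{N,N}$ is $\mu_0^{\otimes N}$ conditioned on $\min_{i\ne j}|x_i-x_j|\ge N^{-1/s}$.
\end{enumerate}
Then there are $C$ and $N_0$ such that, for $N\ge N_0$ and $1\le k\le N$,
$$\sup_{t\le T}H^k_t\le C\,\frac{k(k+\kappa_N)\kappa_N}{N^2}.$$
\end{theorem}

\begin{theorem}\label{lower}
Assume in addition that $|s-d/2|<1$ and, if $s\ge d/2$, that $\mu_T$ is not constant. Then there is $c>0$ such that, for $N$ large and $2\le k\le N$,
$$\sup_{T/2\le t\le T}H^k_t\ge c\,\frac{k(k+\kappa_N)\kappa_N}{N^2}.$$
\end{theorem}

\noindent\textbf{Remarks}
\begin{itemize}
\item Both theorems apply to the Coulomb gas for $d=3,4,5$, with independent initial positions allowed for $d=3$. The exact orders are
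$$\frac{k^2}{N^2}\quad(d=3),\qquad \frac{k^2\log N+k\log^2N}{N^2}\quad(d=4),\qquad \frac{k^2}{N^{5/3}}+\frac{k}{N^{4/3}}\quad(d=5).$$
\item The term $k^2\kappa/N^2$ comes from pair correlations. The term $k\kappa^2/N^2$ comes from a correction to the pressure, which shifts the law of one particle by $\kappa/N$. It is analogous to the excluded volume effect for hard spheres \cite{BC}.
\item The argument of \cite{GGP} needs three changes. First, we use a $\chi^2$ divergence relative to the modulated Gibbs weight of $k$ particles. Gibbs weights were used in the hierarchy in \cite{BJS}, and modulated Gibbs measures appear in \cite{BJW,RS2,FW}. Second, the analogue of $a_2$ in \eqref{ggp} may diverge with $N$, and we show that its large part multiplies only the \emph{increment} of the Fisher information. Third, we reach arbitrary times by removing a negligible mass from the $N$-particle law. This replaces the a priori exponential bound of \cite{HR}.
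\item We do not treat $s>d-2$, $s\ge2d/3$, or unconditioned initial data for $s>d/3$. The constant $C$ depends on $T$.
\end{itemize}

\section{Proof of Theorem \ref{main}}

Constants $C,c$ depend only on $d,s,c_0,T,\mu$, further dependence being shown by a subscript, and $N$ is large. We use a small parameter $\delta>0$ and set
$$K=\lfloor\delta N\rfloor,\qquad r_N=N^{-1/s},\qquad\lambda_k=k^2\kappa/N^2 .$$
We write $\od$ for a quantity that tends to $0$ when $N\to\infty$ and then $\delta\to0$. Note that $N^2r_N^d\le\kappa$, and that $\kappa^2/N\to0$ because $s<2d/3$. We freely use the entropy inequality $\int\varphi\,d\nu\le H(\nu|\nu')+\log\int e^\varphi d\nu'$. We also use that $k\mapsto H(\nu^k|\mu^{\otimes k})/k$ is nondecreasing for the marginals $\nu^k$ of an exchangeable law.

\subsection{Reference measures and exponential moments}

Replace $g$ by $p_\varepsilon*g$ in \eqref{sde}, with $\varepsilon\le\min(N^{-1},r_N^2)$, keeping the same $\mu$ and the same initial law. As there are no collisions, the trajectories converge uniformly, almost surely, when $\varepsilon\to0$. By lower semicontinuity of the entropy, it suffices to prove bounds uniform in $\varepsilon$. From now on $g$ denotes the smooth potential. It satisfies
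\begin{equation}\label{g}
g\asymp(|x|+\sqrt\varepsilon)^{-s},\quad|\nabla g|\le C(|x|+\sqrt\varepsilon)^{-s-1},\quad\Delta g\le C,\quad\int\min(g^2,Ng)\le C\kappa .
\end{equation}
For $0\le a<b\le1$, let $g_{a,b}=c_0\int_{a^2}^{b^2}t^{\frac{d-s}2-1}p_{t+\varepsilon}\,dt$. Since $d-s\ge2$,
\begin{equation}\label{pieces}
0\le g_{a,b}\le C\min\bigl(g,(|x|+a)^{-s}\bigr),\qquad\|g_{a,b}\|_1\le Cb^{d-s},\qquad\|\nabla g_{a,b}\|_1\le Cb .
\end{equation}
The remainder $g-g_{0,b}$ is bounded by $C_b$ in $C^1$, and its Fourier coefficients are nonnegative at nonzero frequencies.

Fix a time and write $\mu=\mu_t$. For a bounded symmetric kernel $w(x,y)$, let
$$\tilde w(x,y)=w(x,y)-\int w(x,\cdot)\,d\mu-\int w(\cdot,y)\,d\mu+\iint w\,d\mu^{\otimes2}.$$
With $\Theta(z)=e^{-z}-1+z$, define
$$U_k[w]=\frac1N\sum_{i<j\le k}\tilde w(x_i,x_j),\qquad\phi_k[w](y)=\frac1N\sum_{j\le k}\tilde w(y,x_j),\qquad Y_k[w]=\int\Theta(\phi_k[w])\,d\mu .$$
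Then $U_{k+1}=U_k+\phi_k(x_{k+1})$, $\int\phi_k\,d\mu=0$ and $\int e^{-\phi_k}d\mu=1+Y_k$. Even functions are identified with convolution kernels. On any half-line $[-A,\infty)$ we have $\Theta(z)\asymp\min(z^2,|z|)$ and $(e^{-z}-1)^2\le C_A\Theta(z)$. Finally, set
$$|w|_*=\sup_x\int|w(x,\cdot)|\,d\mu,\qquad\kappa[w]=|w|_*^2+\sup_x\int\min(w^2,N|w|)(x,\cdot)\,d\mu .$$

\begin{lemma}\label{exp}
For each $A\ge1$ there is $C_A\ge1$ with the following property. Let $w\ge-AN$, $m\ge C_Ak$ and $m|w|_*\le AN$. Let $\Omega$ be the set where $\inf\phi_j[w]\ge-2A$ for all $j<k$. Then
$$\int_\Omega e^{-U_k[w]+mY_k[w]}\,d\mu^{\otimes k}\le\exp\bigl(C_A\,mk\,\kappa[w]/N^2\bigr).$$
If $w\ge0$, then $\Omega$ is the whole space.
\end{lemma}

\begin{proof}
We omit $[w]$, and constants depend only on $A$. Fix $x_1,\dots,x_j$ with $\phi_j\ge-2A$. Then $\chi=e^{-\phi_j}-1$ is bounded and $\int\chi^2d\mu\le CY_j$. Writing $e^{-\tilde w/N}-1=-\tilde w/N+\Theta(\tilde w/N)$, we get
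\begin{equation}\label{step}
Y_{j+1}-Y_j\le\frac{\ell(x_{j+1})}N+C\frac{\kappa[w]}{N^2},\qquad\ell(x)=-\int\chi\,\tilde w(\cdot,x)\,d\mu .
\end{equation}
We have $\int\ell\,d\mu=0$, $|\ell|\le C|w|_*$ and, by Schur's test, $\int\ell^2d\mu\le C|w|_*^2Y_j$. For $0\le m'\le2m$, the function $\xi=m'\ell/N$ is therefore bounded, and
$$\int e^{-\phi_j+\xi}d\mu\le\int(1+\chi)(1+\xi+C\xi^2)\,d\mu\le1+CY_j .$$
Hence
$$\int e^{-U_{j+1}+m'Y_{j+1}}\mu(dx_{j+1})\le e^{-U_j+(m'+C)Y_j+Cm\kappa[w]/N^2}.$$
We iterate from $j=k-1$ down to $j=0$, where $Y_0=0$. This is allowed since $m+Ck\le2m$ for $C_A$ large. The last assertion follows from $\tilde w\ge-2|w|_*$ when $w\ge0$.
\end{proof}

From now on, omitting $[w]$ means $w=g$. Write \eqref{mf} as $\partial_t\mu+\nabla\cdot(u\mu)=0$, where $u=-\nabla\log\mu-\nabla g*\mu$ is computed with the original potential and is smooth. For a vector field $v$, set $c_v(x,y)=(v(x)-v(y))\cdot\nabla g(x-y)$.

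\begin{lemma}
There is $\eta>0$ such that, for $\delta$ small,
\begin{align}
\int e^{-2U_k}d\mu^{\otimes k}&\le e^{C\lambda_k}\qquad(k\le N),\label{Z1}\\
\int e^{-2U_k+3NY_k[2g]}d\mu^{\otimes k}&\le e^{C\kappa}\qquad(k\le K+1),\label{Z2}\\
\int e^{\eta U_N[c_u]-U_N}d\mu^{\otimes N}&\le e^{C\kappa}.\label{Z3}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{exp} with $w=2g$ gives \eqref{Z2}, taking $m=3N$, and gives \eqref{Z1} for $k\le cN$, taking $m=C_1k$. For the other cases, positivity of the Fourier coefficients implies $U_k[g-g_{0,b}]\ge-C_b$. Also $|c_u|\le Cg\le Cg_{0,b}+C_b$. Choose $b$ small and then $\eta$ small. The kernels $w=2g_{0,b}$ and $w=g_{0,b}-\eta c_u+\eta C_b$ are then nonnegative, with $|w|_*\le1/C_1$ and $\kappa[w]\le C\kappa$. Apply Lemma \ref{exp} to them with $A=1$ and $m=C_1N$.
\end{proof}

\subsection{The divergence and its system of differential inequalities}

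Our reference measures are $Q^k=e^{-U_k}\mu^{\otimes k}$, which we do not normalize. Let $f^N$ be a smooth nonnegative symmetric solution of the Fokker--Planck equation of \eqref{sde}, of any mass, with marginals $f^k$. Set
$$h^k=\frac{f^k}{Q^k},\qquad D^k=\int(h^k)^2Q^k,\qquad J^k=\int|\nabla_1h^k|^2Q^k,\qquad E^k=kJ^k .$$
The energy $E^k$ is the Fisher information associated with the divergence $D^k$.

In this subsection $k\le K$ and $\delta$ is small. We write $\phi=\phi_k$ and $Y=Y_k$, and $\phi^{(j)},Y^{(j)}$ for the same quantities with particle $j$ removed. For \emph{every} configuration, \eqref{g} gives
\begin{equation}\label{phi}
\phi\ge-Ck/N,\qquad0\le Y\le Ck/N,\qquad\Delta\phi\le C\delta,\qquad\|\phi\|_1+\|\nabla\phi\|_1\le C\delta .
\end{equation}
Under $Q^{k+1}$, the conditional law of the last particle is $q=e^{-\phi}\mu/(1+Y)$. We denote its mean by a bar.

\begin{lemma}\label{one}
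Let $F$ be smooth on $\T$, and set $\psi=(F-\bar F)e^{-\phi/2}$ and $\zeta=(F-\bar F)e^{-\phi}\mu$. For every configuration,
$$\mathrm{Var}_qF+\|\psi\|_{H^1}^2+\int e^\phi|\nabla\zeta|^2\le C\int|\nabla F|^2dq,\qquad\int|\nabla\phi|\psi^2\le\od\int|\nabla F|^2dq .$$
\end{lemma}

\begin{proof}
An integration by parts gives
$$\int|\nabla F|^2e^{-\phi}=\int|\nabla\psi|^2+\frac14\psi^2|\nabla\phi|^2-\frac12\psi^2\Delta\phi .$$
Moreover $|\int\psi\,d\mu|=|\int\psi(1-e^{-\phi/2})\,d\mu|\le C\sqrt\delta\|\psi\|_2$, so $\|\psi\|_2\le C\|\nabla\psi\|_2$ by Poincar\'e's inequality. With \eqref{phi} we obtain $\|\psi\|_{H^1}^2+\|\psi\nabla\phi\|_2^2\le C\int|\nabla F|^2dq$, which implies the first bound. The set $S=\{|\nabla\phi|>\sqrt\delta\}$ has measure at most $C\sqrt\delta$, and
$\int|\nabla\phi|\psi^2\le\sqrt\delta\|\psi\|_2^2+\|\psi\nabla\phi\|_2\|\psi\one_S\|_2$. Sobolev's inequality gives the second bound.
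\end{proof}

The measures $Q^k$ are not marginals of one another. The next lemma shows that their defect $Y$ may be replaced by its typical size $k\kappa/N^2$, at a small cost in energy.

\begin{lemma}\label{Y}
We have $\displaystyle\int(Y+Y^{(1)})(h^k)^2Q^k\le C\delta J^k+C\frac{k\kappa}{N^2}D^k$.
\end{lemma}

\begin{proof}
Let $z_j=\tilde g(\cdot,x_j)/N$, so that $\int\Theta(z_j)d\mu\le C\kappa/N^2$. From $\Theta(\phi^{(j)})\le C\Theta(\phi)+C\Theta(z_j)$ we get $Y^{(j)}\le CY+C\kappa/N^2$. Next,
$$\sum_j(Y-Y^{(j)})=\int\phi(1-e^{-\phi})\,d\mu-\sum_j\int e^{-\phi}\Theta(-z_j)\,d\mu\ge Y-C\frac{k\kappa}{N^2},$$
because $z\Theta'(z)\ge\Theta(z)$ and $e^{-\phi}\Theta(-z_j)\le Ce^{-z_j}\Theta(-z_j)\le C\Theta(z_j)$. By \eqref{step},
$$Y\le\frac1N\sum_j\ell_j(x_j)+C\frac{k\kappa}{N^2},$$
where the function $\ell_j$ depends on the other particles, is bounded, and satisfies $\int\ell_jd\mu=0$ and $\int\ell_j^2d\mu\le CY^{(j)}$. Let $q_j$ be the conditional law of $x_j$ under $Q^k$. Then $|\int\ell_jdq_j|\le|\int\ell_j(e^{-\phi^{(j)}}-1)d\mu|\le CY^{(j)}$. Expanding $h^k$ around its $q_j$-mean gives
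$$\int\ell_j(h^k)^2dq_j\le CY^{(j)}\int(h^k)^2dq_j+C\,\mathrm{Var}_{q_j}h^k .$$
By Lemma \ref{one} and symmetry, $\int Y(h^k)^2Q^k\le C\delta\int Y(h^k)^2Q^k+C\delta J^k+Ck\kappa N^{-2}D^k$. The first term on the right is absorbed.
\end{proof}

Since $s<2d/3$, we can fix $\gamma\in(0,1)$ with $\gamma>\frac{2s-d}{d-s}$. Let $\omega_k=\min\bigl(\kappa,(N/k)^\gamma\bigr)$.

\begin{proposition}\label{system}
There are $M_1,M_2$, independent of $\delta$, such that for $\delta$ small and $\kappa\le k\le K$,
\begin{equation}\label{hier}
\frac d{dt}D^k\le-\frac12E^k+\beta_k(E^{k+1}-E^k)+M_1k(D^{k+1}-D^k)+M_2\lambda_kD^k,
\end{equation}
where $\beta_k=\frac14+M_1\omega_k$. Moreover,
\begin{equation}\label{top}
\frac d{dt}D^K\le-\frac12E^K+N^C(D^K+D^{K+1}).
\end{equation}
\end{proposition}

\begin{proof}
We write $\|\cdot\|$ for the norm of $L^2(Q^k)$ or $L^2(Q^{k+1})$, and $y=x_{k+1}$. Steps 1 to 4 hold for all $1\le k\le K$.

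\emph{Step 1: the time derivative.} The BBGKY hierarchy reads
$$\partial_tf^k=\sum_{i\le k}\nabla_i\cdot\Bigl(\nabla_if^k+\frac1N\sum_{j\le k,\,j\ne i}\nabla g(x_i-x_j)f^k+\frac{N-k}N\int\nabla g(x_i-y)f^{k+1}dy\Bigr).$$
When we insert $f^k=h^kQ^k$, the interactions among the first $k$ particles cancel:
\begin{equation}\label{bbgky}
\partial_tf^k+\sum_i\nabla_i\cdot(u(x_i)f^k)=\sum_i\nabla_i\cdot\Bigl[Q^k\Bigl(\nabla_ih^k+e_N(x_i)h^k+\frac{N-k}NR_i\Bigr)\Bigr].
\end{equation}
Here $e_N=-N^{-1}\nabla g*\mu+O(\varepsilon)=O(1/N)$ and
$$R_i=\int\nabla_{x_i}\tilde g(x_i,y)\,h^{k+1}e^{-\phi(y)}\mu(dy).$$
Similarly $\partial_tQ^k+\sum_i\nabla_i\cdot(u(x_i)Q^k)=-S_kQ^k$, where $S_k=\partial_tU_k+\sum_iu(x_i)\cdot\nabla_iU_k$. The transport terms cancel in the derivative of $D^k$, and Young's inequality gives
\begin{equation}\label{dD}
\frac d{dt}D^k\le-E^k+2k\|R_1\|^2+\frac{Ck}{N^2}D^k+\int S_k(h^k)^2Q^k .
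\end{equation}

\emph{Step 2: the term $S_k$.} Differentiating the centering in $\tilde g$ gives $\partial_tU_k=-\sum_j\int\phi^{(j)}\partial_t\mu$. Consequently,
\begin{equation}\label{S}
S_k=\sum_{j\le k}\Bigl(u(x_j)\cdot\nabla\phi^{(j)}(x_j)-\int\phi^{(j)}\partial_t\mu\Bigr)=U_k[c_u].
\end{equation}
Use the notation of Lemma \ref{one}, and let $\alpha=\int\phi\,\partial_t\mu=O(\delta)$. Expanding $F=\bar F+e^{\phi/2}\psi$ and integrating by parts,
\begin{align*}
\int(u\cdot\nabla\phi-\alpha)F^2e^{-\phi}d\mu={}&-\bar F^2\Bigl(\int\Theta(\phi)\partial_t\mu+\alpha Y\Bigr)+4\bar F\int(e^{-\phi/2}-1)\nabla\cdot(u\mu\psi)\\
&+\int(u\cdot\nabla\phi-\alpha)\psi^2d\mu\\
\le{}&CY\bar F^2+\Bigl(\frac1{16}+\od\Bigr)\int|\nabla F|^2dq .
\end{align*}
We apply this to $h^k$ in each variable $x_j$, with $\phi^{(j)}$ in place of $\phi$. Lemma \ref{Y} yields
\begin{equation}\label{Sbound}
\int S_k(h^k)^2Q^k\le\frac18E^k+C\lambda_kD^k .
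\end{equation}
By \eqref{g}, $|\nabla g|^2e^{-g/N}\le N^C$, so $\|R_1\|^2\le N^CD^{k+1}$. This proves \eqref{top}.

\emph{Step 3: the mean part of $R_1$.} We have $\overline{h^{k+1}}=h^k/(1+Y)$, and hence $R_i=\frac{h^k}{1+Y}B_i+\Gamma_i$, where
$$B_i=\int\nabla_{x_i}\tilde g(x_i,y)e^{-\phi}\mu(dy),\qquad\Gamma_i=\Gamma_i[g,h^{k+1}],$$
$$\Gamma_i[w,F]=\int\nabla w(x_i-y)(F-\bar F)e^{-\phi}\mu(dy)=\int w(x_i-y)\nabla\zeta(y)\,dy .$$
Split $B_1=B'+B''$, where $B'$ is obtained by replacing $\phi$ with $\tilde g(x_1,\cdot)/N$. Then
$$B'=-N\nabla_{x_1}\int\Theta(\tilde g/N)\,d\mu=-\int\Bigl[\Theta'(\tilde g/N)(\nabla_{x_1}+\nabla_y)\tilde g\;\mu+N\Theta(\tilde g/N)\nabla\mu\Bigr]dy .$$
Since $(\nabla_{x_1}+\nabla_y)\tilde g$ is bounded, $|B'|\le C\kappa/N$. Next, $|B''|\le C\bigl[(1+|\nabla g|)*|e^{-\phi^{(1)}}-1|\bigr](x_1)$, and $\nabla g$ is bounded in some $L^p$ with $p>1$. Thus $\int|B''|^2dx_1\le CY^{(1)}$ and $\|B''\|_\infty=\od$. Expanding $h^k$ around its mean in $x_1$ and using Lemmas \ref{one} and \ref{Y}, we find
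\begin{equation}\label{B}
\|h^kB_1\|^2\le\od J^k+C\frac{(k+\kappa)\kappa}{N^2}D^k .
\end{equation}
We also have $\int g(x_1-y)^2e^{-\phi}dy\le C\int g^2e^{-g/N}\le C\kappa$, so Lemma \ref{one} gives the rough bound
\begin{equation}\label{rough}
\|\Gamma_1\|^2\le C\kappa J^{k+1}.
\end{equation}

\emph{Step 4: two increments.} Let $V^k=\|h^{k+1}-\overline{h^{k+1}}\|^2$. By Lemma \ref{Y},
\begin{equation}\label{V}
0\le V^k=D^{k+1}-\int\frac{(h^k)^2}{1+Y}Q^k\le D^{k+1}-D^k+C\delta J^k+C\frac{k\kappa}{N^2}D^k .
\end{equation}
Let $\hat x=(x_2,\dots,x_k)$, and let $P$ be the conditional expectation given $(y,\hat x)$ under $Q^{k+1}$. Differentiating under the integral in $x_1$ and using symmetry,
\begin{equation}\label{comm}
\nabla_yPh^{k+1}=P\nabla_yh^{k+1}-\frac{\Gamma_1}{N(1+Y)},\qquad P\nabla_yh^{k+1}=\frac{\nabla_1h^k+R_1/N}{1+Y},
\end{equation}
where $\Gamma_1,R_1,Y,\nabla_1h^k$ are evaluated at $(y,\hat x)$. Set
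$$W^k=\|(1-P)\nabla_yh^{k+1}\|^2=J^{k+1}-\int\frac{|\nabla_1h^k+R_1/N|^2}{1+Y}Q^k .$$
By \eqref{phi}, $W^k\le J^{k+1}-(1-Ck/N)J^k+\|R_1\|^2/N$. With \eqref{B} and \eqref{rough}, this gives
\begin{equation}\label{W}
0\le W^k\le J^{k+1}-J^k+\frac CN\Bigl(kJ^k+\kappa J^{k+1}+\frac{(k+\kappa)\kappa}{N^2}D^k\Bigr).
\end{equation}

\emph{Step 5: the singular term.} Let $k\ge\kappa$. For $b$ small, set $a=b(k/N)^{1/(d-s)}\ge br_N$ and write $g=g_{0,a}+g_{a,b}+(g-g_{0,b})$. The smooth part contributes at most $C_bV^k$ to $\|\Gamma_1\|^2$.

For the innermost part, note that $\sum_ig_{0,a}(x_i-y)\le CN(\phi(y)+C)\le CNe^{\phi(y)}$. Therefore
$$\sum_i|\Gamma_i[g_{0,a},h^{k+1}]|^2\le CN\|g_{0,a}\|_1\int e^\phi|\nabla\zeta|^2 .$$
Since $N\|g_{0,a}\|_1\le Cb^2k$, symmetry and Lemma \ref{one} give $\|\Gamma_1[g_{0,a},h^{k+1}]\|^2\le Cb^2J^{k+1}$.

For the middle part, \eqref{pieces} gives $\|g_{a,b}\|_2^2\le C_b\omega_k$. Write $h^{k+1}=h'+h''$ with $h'=Ph^{k+1}$. By Lemma \ref{one}, \eqref{comm} and \eqref{rough},
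$$\|\Gamma_1[g_{a,b},h'']\|^2\le C_b\omega_k\|\nabla_yh''\|^2\le C_b\omega_k\bigl(W^k+\kappa N^{-2}J^{k+1}\bigr).$$
The function $h'$ does not depend on $x_1$, so for it the $L^1$ norm of the force is enough. Let $m(\hat x)$ be its conditional mean in $y$ under $Q^k(y,\hat x)$. By \eqref{pieces} and Cauchy--Schwarz,
$$|\Gamma_1[g_{a,b},h']|^2\le Cb\int\bigl(|\nabla g_{a,b}(x_1-y)|+b\bigr)|h'-m|^2e^{-\phi}\mu(dy).$$
We integrate first in $x_1$, using $Q^{k+1}\le CQ^k(y,\hat x)$. Lemma \ref{one}, \eqref{comm} and \eqref{rough} then give $\|\Gamma_1[g_{a,b},h']\|^2\le Cb^2\|\nabla_yh'\|^2\le Cb^2J^{k+1}$.

We can thus fix $b$, and then $M_1$, so that for $N$ large
$$4\|\Gamma_1\|^2\le\tfrac18J^{k+1}+M_1\omega_kW^k+M_1V^k .$$
Insert this, \eqref{Sbound} and \eqref{B} in \eqref{dD}, and then use \eqref{V} and \eqref{W}. Since $\omega_k\kappa/N\le\omega_kk/N\le\delta^{1-\gamma}$, for $\delta$ small we obtain
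$$\frac d{dt}D^k\le-\frac34kJ^k+\frac14kJ^{k+1}+M_1\omega_kk(J^{k+1}-J^k)+M_1k(D^{k+1}-D^k)+M_2\lambda_kD^k .$$
As $kJ^{k+1}\le E^{k+1}$, this implies \eqref{hier}.
\end{proof}

\subsection{The initial data and the last level of the system}

Set $r=r_N(\log N)^{-1/d}$ in case (a) and $r=r_N$ in case (b). Let $\varrho(x)=\min(|x|^{-s},N)$ and
$$\cA_k=\Bigl\{\min_{i<j\le k}|x_i-x_j|\ge r\Bigr\},\qquad\cG_k=\Bigl\{\sup_y\sum_{j\le k}\varrho(y-x_j)\le M_0N\Bigr\}.$$
Let $F_0$ be $\mu_0^{\otimes N}$ conditioned on $\cA_N$, and let $F_t$ be the law of the system started from $F_0$. Adding the particles one at a time shows that $\mu_0^{\otimes k}(\cA_k)\ge e^{-C\lambda_k}$.

\begin{lemma}\label{init}
For $M_0$ large, $\cG_N^c$ has probability at most $N^{-4}$ under both $F_0$ and $\mu_0^{\otimes N}$. For $\delta$ small, the marginals of $F_0\one_{\cG_N}$ satisfy $D^k\le e^{C\lambda_k}$ for $\kappa\le k\le K$. Moreover, for some $\theta\ge c\delta^2$,
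\begin{equation}\label{globalinit}
\int_{\cG_N}e^{\theta U_N[g\wedge N]}d\mu_0^{\otimes N}+\int_{\cA_N\cap\cG_N}e^{\theta U_N}d\mu_0^{\otimes N}\le e^{C\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Under either law, the density of a particle given the others is at most $2\mu_0$, since $Nr^d\to0$. For $z=\frac14\log N$ and fixed $y$, it follows that
$$\mathbb E\exp\Bigl(\frac zN\sum_j\varrho(y-x_j)\Bigr)\le\exp\bigl(Cz+Cz^2e^z\kappa/N\bigr)\le N^C .$$
Moving $y$ by $r_N$ changes $\varrho$ by a bounded factor. A union bound over an $r_N$-net proves the first claim.

Let $k\le K$. Lemma \ref{exp} applies to $w=-4(g\wedge N)$ and $m=C_Ak$, with $A$ so large that $\cG_k\subset\Omega$. It gives $\int_{\cG_k}e^{4U_k[g\wedge N]}d\mu_0^{\otimes k}\le e^{C\lambda_k}$. Next, $\|(g-N)_+\|_1\le CNr_N^d$, so on $\cA_k$
$$U_k[(g-N)_+]\le C\lambda_k+C(r_N/r)^s\,\#\{i<j:|x_i-x_j|\le Cr_N\}.$$
On $\cG_k$, a ball of radius $Cr_N$ contains a bounded number of particles. Integrating one particle at a time,
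$$\int_{\cA_k\cap\cG_k}e^{4U_k[(g-N)_+]}d\mu_0^{\otimes k}\le\exp\bigl(C\lambda_k+Ck^2r_N^de^{C(r_N/r)^s}\bigr)\le e^{C\lambda_k}.$$
In case (a) the last step uses $r_N^d\le N^{-3}$ and $(r_N/r)^s=o(\log N)$. By Cauchy--Schwarz,
\begin{equation}\label{attr}
\int_{\cA_k\cap\cG_k}e^{2U_k}d\mu_0^{\otimes k}\le e^{C\lambda_k}.
\end{equation}
For $\theta=\frac{K(K-1)}{N(N-1)}$, the function $\theta U_N[w]$ is the average of $U_K[w]$ over all subsets of $K$ particles. Jensen's inequality now gives \eqref{globalinit}.

Let $\Pi(x_1,\dots,x_k)$ be the probability that $N-k$ independent points of law $\mu_0$ lie at distance at least $r$ from each other and from $x_1,\dots,x_k$. Given the other constraints, the constraint due to $x_i$ fails with probability at most $CNr^d\le C\kappa/N$. So $\Lambda=\log\Pi-\int\log\Pi\,d\mu_0^{\otimes k}$ has oscillation at most $C\kappa/N$ in each variable. The bounded differences inequality gives $\int e^{z\Lambda}d\mu_0^{\otimes k}\le e^{Cz^2k\kappa^2/N^2}$ for all real $z$. The $k$-th marginal of $F_0\one_{\cG_N}$ is at most
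$$Z^{-1}\one_{\cA_k\cap\cG_k}e^\Lambda\mu_0^{\otimes k},\qquad Z=\int_{\cA_k}e^\Lambda d\mu_0^{\otimes k}\ge\frac{\mu_0^{\otimes k}(\cA_k)^2}{\int e^{-\Lambda}d\mu_0^{\otimes k}} .$$
By Cauchy--Schwarz and \eqref{attr}, $D^k\le e^{C\lambda_k}$ for $k\ge\kappa$.
\end{proof}

The first bound below is the modulated free energy estimate of \cite{BJW}, with the error term given by \eqref{Z3}.

\begin{lemma}\label{global}
Let $f^N\ge0$ be a solution with bounded initial data. If it has mass one, then for $t\le T$
\begin{equation}\label{entN}
H(f^N_t|\mu_t^{\otimes N})\le C\Bigl(\Bigl[\int f_0^N\log h^N_0\Bigr]_++\kappa\Bigr).
\end{equation}
If $1<p(0)\le5$ and $1-1/p(t)=(1-1/p(0))e^{-t/\eta}$, then for any mass
\begin{equation}\label{renyi}
\|h^N_t\|_{L^{p(t)}(Q^N_t)}\le e^{C\kappa}\|h_0^N\|_{L^{p(0)}(Q_0^N)}.
\end{equation}
The same bounds hold from any starting time.
\end{lemma}

\begin{proof}
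By \eqref{Z3} and \eqref{S}, every probability $\nu$ satisfies $\eta\int S_Nd\nu\le\mathcal E(\nu)+C\kappa$, where $\mathcal E(\nu)=H(\nu|\mu^{\otimes N})+\int U_Nd\nu$. Equation \eqref{bbgky} also holds for $k=N$, with no term $R_i$. It gives $\frac d{dt}\mathcal E(f^N)\le\int S_Nf^N+C/N$. By \eqref{Z1}, $H(\nu|\mu^{\otimes N})\le2\mathcal E(\nu)+C\kappa$, and Gronwall's lemma proves \eqref{entN}.

Now let $Z=\int(h^N)^pQ^N$ and $\nu=(h^N)^pQ^N/Z$. The same equation gives
$$\frac d{dt}\log Z\le(p-1)\int S_Nd\nu+\frac CN+\frac{\dot p}p\bigl(\mathcal E(\nu)+\log Z\bigr).$$
Since $\dot p/p=-(p-1)/\eta$, we get $\frac d{dt}(p^{-1}\log Z)\le C\kappa$.
\end{proof}

We now define the solution to which Proposition \ref{system} will be applied. Let $\Upsilon=e^{\delta^2N/100}$, and let $\tau>0$ be the time that $p(t)$ takes to go from $5$ to $4$. Start from $F_0\one_{\cG_N}$, follow the Fokker--Planck equation, and at the times $0,\tau,2\tau,\dots$ replace $f^N$ by $\min(f^N,\Upsilon Q^N)$. These cuts preserve symmetry and can only decrease each $D^k$.

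By \eqref{globalinit} and \eqref{renyi}, the solution without cuts satisfies $\int(h^N)^pQ^N\le e^{C\kappa}$ at each time, for some $p\ge1+c_\delta$. It dominates $f^N$, so each cut removes a mass at most $\Upsilon^{-c_\delta}e^{C\kappa}$. Hence
\begin{equation}\label{mass}
f^N_t\le F_t,\qquad\int(F_t-f_t^N)\le2N^{-4},\qquad\|h^N_t\|_{L^4(Q_t^N)}\le\Upsilon e^{C\kappa}\qquad(t\le T),
\end{equation}
where the last bound follows from \eqref{renyi} between cuts and from \eqref{Z1}.

For $n\in\{K,K+1\}$, let $\Xi=\int e^{U_n-U_N}\mu(dx_{n+1})\cdots\mu(dx_N)$. Cauchy--Schwarz and \eqref{Z1} give $\Xi\le e^{C\kappa+NY_n[2g]/2}$. By \eqref{Z2},
$$D^n\le\int(h^N)^2\,\Xi\,Q^N\le\|h^N\|_{L^4(Q^N)}^2\Bigl(\int\Xi^3Q^n\Bigr)^{1/2}\le\Upsilon^2e^{C\kappa}.$$
Together with \eqref{top}, this yields
\begin{equation}\label{topbound}
\sup_{t\le T}D_t^K+\int_0^TE_t^K\,dt\le e^{\delta^2N/10}.
\end{equation}

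\subsection{Solving the system of inequalities}

By Cauchy--Schwarz, \eqref{Z1} and \eqref{mass}, we have $D^j\ge(\int f^j)^2/\int Q^j\ge1-C_0\lambda_j$. Thus $\hat D^j=D^j-1+C_0\lambda_j$ is nonnegative. It satisfies \eqref{hier} with the last term replaced by $M_2\lambda_j(\hat D^j+1)$. By Lemma \ref{init}, there is $A\ge1$ such that $\hat D_0^j\le A\lambda_je^{A\lambda_j}$ for $\kappa\le j\le K$.

As in \cite{W}, we sum the levels with weights in order to eliminate the energies. Let $L=4M_1+M_2$ and $K_t=\frac K2e^{-Lt}$. Let $k_0=\lceil L_0\kappa\rceil$, with $L_0$ to be chosen, and fix $k_0\le k\le K_T/2$. Define
$$\pi_j(t)=e^{-\Psi(t,j)},\qquad\Psi(t,j)=e^{Lt}\Bigl(\frac jk+A\lambda_j+\frac{(j-K_t)_+^2}N\Bigr).$$
The function $\Psi$ is convex and increasing in $j$. For $k<j\le K$,
$$\beta_{j-1}-\beta_j\le C\frac\kappa k,\qquad\beta_{j-1}\partial_j\Psi\le C\Bigl(\frac\kappa k+\frac{\kappa^2}N+\delta^{1-\gamma}\Bigr).$$
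Fix $L_0$ large and $\delta$ small so that both quantities are at most $1/12$. From now on, constants may depend on these choices. Then $\pi_{j-1}\le(1+2\partial_j\Psi)\pi_j$, and so
$$\pi_{j-1}\beta_{j-1}-\pi_j\bigl(\beta_j+\tfrac12\bigr)\le-\tfrac14\pi_j .$$
Direct differentiation gives $j\partial_j\Psi\le\frac2L\partial_t\Psi$ and $\lambda_j\le\frac1L\partial_t\Psi$. Hence
$$\dot\pi_j+M_1\bigl((j-1)\pi_{j-1}-j\pi_j\bigr)+M_2\lambda_j\pi_j\le0 .$$
Both inequalities also hold for $j=k$ if the terms with $\pi_{k-1}$ are omitted. Summing over the levels, between cuts,
$$\frac d{dt}\sum_{j=k}^{K-1}\pi_j\hat D^j+\frac14\sum_{j=k}^{K-1}\pi_jE^j\le M_2\sum_{j=k}^{K-1}\pi_j\lambda_j+CN\pi_{K-1}(E^K+\hat D^K).$$
We have $\pi_{K-1}\le e^{-\delta^2N/5}$, so the time integral of the last term is exponentially small by \eqref{topbound}. The other term on the right and the initial value are both at most $C\sum_je^{-j/k}\lambda_j\le Ck\lambda_k$. Finally, $\pi_j\ge ce^{-C\lambda_k}$ for $k\le j\le2k$. We conclude that
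\begin{equation}\label{solved}
\sup_{t\le T}\sum_{j=k}^{2k}\hat D^j_t+\int_0^T\sum_{j=k}^{2k}E_t^j\,dt\le Ck\lambda_ke^{C\lambda_k}.
\end{equation}

For each $t$ there is therefore $j\in[k,2k]$ with $D^j_t\le e^{C\lambda_k}$. Let $1-m$ be the mass of $f^N_t$, and let $\nu=f^j_t/(1-m)$. Jensen's inequality and \eqref{Z1} give
$$H(\nu|\mu^{\otimes j})\le\log\frac{D^j}{(1-m)^2}-\int U_jd\nu\le C\lambda_k+\frac12H(\nu|\mu^{\otimes j}).$$
Since $\Delta g\le C$, the maximum principle gives $F_t\le e^{CN}$. By convexity, the removed mass contributes at most $m(CN+\log(1/m))\le N^{-2}$ to the entropy. Thus the marginals of $F_t$ satisfy
$$H(F^k_t|\mu_t^{\otimes k})\le H(F^j_t|\mu_t^{\otimes j})\le C\lambda_k\qquad(k_0\le k\le K_T/2).$$
For $k\le k_0$, we deduce $H(F^k_t|\mu_t^{\otimes k})\le C\frac k{k_0}\lambda_{k_0}\le Ck\kappa^2/N^2$. For $k\ge K_T/2$ we have $\kappa\le C\lambda_k$, and we use \eqref{entN}. Its right-hand side is $O(\kappa)$: on $\cG_N$ this follows from \eqref{globalinit} and Jensen's inequality, while $U_N\le N^3$ on $\cA_N\setminus\cG_N$, which has probability at most $N^{-4}$. This proves the announced bound for $F_t$, and hence the theorem in case (b).

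In case (a), $\kappa=1$ and $\mu_0^{\otimes N}=(1-\sigma)F_0+\sigma G_0$, where $G_0$ is the law conditioned on $\cA_N^c$ and $\sigma\le CN^2r^d\le C/(N\log N)$. We have
$$\sigma\int G_0\log\frac{G_0}{Q^N_0}=\sigma\log\frac1\sigma+\int_{\cA_N^c}U_Nd\mu_0^{\otimes N}\le\frac CN .$$
Indeed, $U_N[(g-N)_+]$ has $L^1$ norm at most $CN^2r_N^d\le C/N$. The term $U_N[g\wedge N]$ contributes at most $C\sigma\log(C/\sigma)$ on $\cG_N$, by \eqref{globalinit}, and at most $CN^{-2}$ outside $\cG_N$. Let $G_t$ be the law started from $G_0$. By convexity and \eqref{entN},
$$H^k_t\le H(F_t^k|\mu_t^{\otimes k})+\frac kN\,\sigma H(G_t|\mu_t^{\otimes N})\le C\frac{k^2}{N^2}.$$
This completes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{lower}}

We keep the solution $f^N$ constructed above, and first show that pairs of particles are close to local equilibrium. Take $k=k_0$ in \eqref{solved} and recall that $\kappa^2\le N$. Then $D^j\le C$ for $k_0\le j\le2k_0$, and $\int_0^TJ^jdt\le C\kappa^2/N^2$ for one such $j$. The identity in \eqref{V} gives $D^k\le(1+Ck/N)D^{k+1}$, so $D^k\le C$ for all $k\le2k_0$. For these $k$, \eqref{W} gives
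$$J^k\le(1+C\kappa/N)J^{k+1}+C\kappa^2/N^3 .$$
After $O(\kappa)$ iterations, we get $\int_0^TJ^2dt\le C\kappa^2/N^2$.

Let $w$ be a symmetric kernel with $|w|\le C|x-y|^{-s}\one_{|x-y|\le2b}$. Since $s<d/2+1$, we have $\|\tilde w(x,\cdot)\|_{2d/(d+2)}\le Cb^{d/2+1-s}$. Write $q_x$ for the measure $q$ associated with one particle at $x$. Lemma \ref{one} and Sobolev's inequality give
\begin{equation}\label{loceq}
\int_0^T\Bigl|\iint\tilde w\,f^2-\int f^1(x)\int\tilde w(x,\cdot)\,dq_x\,dx\Bigr|dt\le Cb^{d/2+1-s}\frac\kappa N .
\end{equation}
Since $\tilde w$ is centered, we also have
\begin{equation}\label{eq}
(1+Y_1)\int\tilde w(x,\cdot)\,dq_x=-\int w(x,y)\bigl(1-e^{-g(x-y)/N}\bigr)\mu(dy)+O\Bigl(\frac{b^{d-s}}N\Bigr).
\end{equation}
Below, $\chi_b$ is a continuous radial cutoff with values in $[0,1]$, equal to $1$ on $|x|\le b$ and to $0$ on $|x|\ge2b$.

\subsection{Pair correlations}
Take $w=\varrho\chi_b$ if $s\ge d/2$, and $w=b^{-s}\chi_b$ if $s<d/2$. For $b$ small and $N$ large, \eqref{eq} is at most $-c\kappa/N$ in the first case and at most $-cb^{d-2s}/N$ in the second, with $c$ independent of $b$. Since $|s-d/2|<1$, this dominates the error in \eqref{loceq} for a fixed small $b$. The removed mass is negligible by \eqref{mass}. So is $\sigma G_t$ in case (a), where $w$ is bounded independently of $N$. Letting $\varepsilon\to0$, we find $t\in[T/2,T]$ such that the original system satisfies
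$$\iint\tilde w\,d\mu_t^{2,N}\le-c\kappa/N .$$
For $z>0$ small, Lemma \ref{exp} applies to $zw$ with $m=C_1k$, for every $k\le N$, and $\kappa[zw]\le Cz^2\kappa$. For $k\ge2$, the entropy inequality gives
$$H^k_t\ge-z\int U_k[w]\,d\mu_t^{k,N}-Cz^2\lambda_k\ge(cz-Cz^2)\lambda_k .$$
Thus $H^k_t\ge ck^2\kappa/N^2$, which proves the theorem when $s<d/2$.

\subsection{The law of one particle}
Let $s\ge d/2$, so that $\kappa\to\infty$. Take $\varphi=-\mu_T^2$. Since $\int\mu_T^2\Delta\varphi=\int|\nabla\mu_T^2|^2>0$, there is an interval $I\subset[T/2,T]$ on which $\int\mu_t^2\Delta\varphi\ge c$. Let $v=\nabla\varphi$. By symmetry, the first equation of the hierarchy reads
$$\frac d{dt}\int\varphi f^1=\int\Delta\varphi\,f^1-\frac{N-1}{2N}\iint c_vf^2 .$$
Subtract the same identity for $\mu$ and center $c_v$. Since $\int c_v(\cdot,y)\mu(dy)$ is bounded in $C^1$, \eqref{mass} gives
\begin{equation}\label{first}
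\Bigl|\int_I\iint\tilde c_vf^2\,dt\Bigr|\le C\sup_{t\in I}\mathcal W_1(\mu_t^{1,N},\mu_t)+\frac CN,
\end{equation}
where $\mathcal W_1$ is the Wasserstein distance.

Split $c_v=w+w'$ with $w=c_v\chi_b(x-y)$. The kernel $w'$ is bounded by $C_b$. Let $n=\lfloor N/\sqrt\kappa\rfloor$, so that $H^n_t\le C$ by the upper bound. Apply Lemma \ref{exp} with $k=n$ and $m=C_1n$ to $z\frac Nn(C_b\pm w')$, for $z$ small depending on $b$. With the entropy inequality, we obtain $|\iint\tilde w'f^2|\le C_b/n=o(\kappa/N)$.

For $w$, let $\varepsilon\to0$ in \eqref{eq} and expand $v$ and $\mu$ around $x$. As $\nabla g(z)\sim-sg(z)z/|z|^2$ at the origin, we get, uniformly in $x$ and $t$,
$$\int\tilde w(x,\cdot)\,dq_x=\frac sd\,\mu(x)\Delta\varphi(x)\int g\bigl(1-e^{-g/N}\bigr)+o\Bigl(\frac\kappa N\Bigr),\qquad\int g\bigl(1-e^{-g/N}\bigr)\asymp\frac\kappa N .$$
Moreover $\|f^1-\mu\|_1\le C\kappa/N$ by the upper bound. For $b$ small, \eqref{loceq} then shows that the left-hand side of \eqref{first} is at least $c\kappa/N$ as $\varepsilon\to0$. Hence $\sup_I\mathcal W_1(\mu^{1,N}_t,\mu_t)\ge c\kappa/N$ for the original system. By Pinsker's inequality,
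$$\sup_{t\in I}H^k_t\ge k\sup_{t\in I}H^1_t\ge c\,\frac{k\kappa^2}{N^2}.$$
Together with the bound from pair correlations, this proves Theorem \ref{lower}.\qed

\end{document}
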